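\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\schr}{e^{it\Delta}}
\newcommand{\bbr}{\mathbb R}
\newcommand{\bbt}{\mathbb T}
\newcommand{\bbz}{\mathbb Z}
\newcommand{\ep}{\epsilon}
\newcommand{\inp}[2]{\langle #1,#2\rangle}

\begin{document}
\title[The mass critical Hartree equation on tori]
{Interaction estimates of periodic Schr\"odinger waves and the mass critical Hartree equation on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35Q40, 42B37}
\keywords{mixed norm estimates, periodic Schr\"odinger waves, mass critical Hartree equation, global well-posedness, blowup}

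\begin{abstract}
We prove a mixed norm estimate, with no loss of derivatives, for the product of two Schr\"odinger waves on a rational or irrational rectangular torus $\bbt^n$, $n\ge3$. We use it to show that the mass critical Hartree equation on $\bbt^n$ is globally well-posed in the critical space $L^2$. This holds for all data in the defocusing case, and for all data with mass below that of the Euclidean ground state in the focusing case. The latter threshold is sharp.
\end{abstract}
\maketitle

\section{Introduction}

On $\bbr^n$, mass critical Schr\"odinger equations can be solved in $L^2$ because of the Strichartz estimate
\[\|\schr f\|_{L^q_tL^r_x}\lesssim\|f\|_{L^2},\qquad \tfrac2q+\tfrac nr=\tfrac n2,\quad q>2.\]
The situation is different on a torus
\[\bbt^n=\bbr^n/\Gamma,\qquad \Gamma=\ell_1\bbz\times\dots\times\ell_n\bbz,\qquad \ell_1,\dots,\ell_n>0.\]
On the square torus the estimate with $q=r=2(n+2)/n$ fails even on a bounded time interval (see Bourgain \cite{bo}). What remains true is that, if $\widehat f$ is supported in a cube of side length $2N\ge2$, then
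\begin{equation}\label{str}
\|\schr f\|_{L^p([0,1]\times\bbt^n)}\lesssim N^{\frac n2-\frac{n+2}p}\|f\|_{L^2},\qquad p>\tfrac{2(n+2)}n.
\end{equation}
This was proved by Bourgain and Demeter \cite{bd} up to a factor $N^\ep$, which was removed by Killip and Vi\c san \cite[Theorem 1.1]{kv}.

Estimates of this kind lead to critical well-posedness when the critical Sobolev index is positive (\cite{htt1,htt2,ip,kk,kw}). They do not reach the index zero, and for power nonlinearities there is a real obstruction. The cubic equation on $\bbt^2$ was shown by Herr and Kwak \cite{hk} to be globally well-posed in $H^s$ for every $s>0$ (below the ground state in the focusing case), but its flow is not smooth on $L^2$, even near the origin (Kishimoto \cite{ki}).

Our first result says that there is no such obstruction for the interaction of Hartree type. For $x\in\bbt^n$ we write $|x|$ for the distance from $x$ to the origin.

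\begin{thm}\label{linear}
Let $n\ge3$. For $f,g\in L^2(\bbt^n)$,
\begin{equation}\label{main-est}
\int_0^1\iint_{\bbt^n\times\bbt^n}\frac{|\schr f(x)|^2\,|\schr g(y)|^2}{|x-y|^2}\,dx\,dy\,dt\lesssim\|f\|_{L^2}^2\|g\|_{L^2}^2.
\end{equation}
In particular,
\begin{equation}\label{mixed}
\|\schr f\,\overline{\schr g}\|_{L^2_t([0,1];H^{1-n/2}_x)}\lesssim\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}
\end{thm}

\noindent The Euclidean form of \eqref{mixed} is due to Ozawa and Tsutsumi \cite{ozt}. The condition $n\ge3$ cannot be dropped, since for $n=2$ the inequality \eqref{mixed} is the false $L^4$ estimate mentioned above.

For the proof we decompose the kernel dyadically and cut the waves into frequency cubes of the matching size, as Chae, Cho and Lee \cite{ccl} did on $\bbr^n$. A single scale is controlled by \eqref{str}, and the whole difficulty is to add the scales without a logarithm. On $\bbr^n$ the interaction of two cubes tends to zero as they separate. On $\bbt^n$ it does not, because the waves meet again. However, the part which survives is smaller by a power of the size of the cubes, and so it can be summed.

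\smallskip

We apply Theorem \ref{linear} to the Cauchy problem
\begin{equation}\label{hartree}
\begin{cases}
iu_t+\Delta u=(W*|u|^2)u,\quad (t,x)\in\bbr\times\bbt^n,\\
u(0)=u_0\in L^2(\bbt^n).
\end{cases}
\end{equation}
Here $n\ge3$ and $W$ is a real measurable function with
\begin{equation}\label{W}
|W(x)|\lesssim|x|^{-2},\qquad\lim_{x\to0}|x|^2W(x)=\kappa\in\{+1,-1\}.
\end{equation}
The main example is $W*|u|^2=\kappa c_n|\nabla|^{2-n}|u|^2$, where the zero mode is removed and $c_n>0$ is a normalizing constant. By Poisson summation, this $W$ is smooth away from the origin and differs from $\kappa|x|^{-2}$ by a smooth function near the origin. For $n=4$ it gives the periodic Schr\"odinger--Poisson system.

By a solution on an interval $I$ we mean a function $u\in C(I;L^2)$ which satisfies Duhamel's formula and for which
\[P(u(t))\equiv\iint\frac{|u(t,x)|^2|u(t,y)|^2}{|x-y|^2}\,dx\,dy\]
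is locally integrable on $I$.

On $\bbr^n$, with $W=\kappa|x|^{-2}$, the equation is $L^2$ critical. Miao, Xu and Zhao \cite{mxz} solved it globally for radial $L^2$ data. For general data in the defocusing case, Chae and Kwon \cite{ck} obtained global well-posedness in $H^s$ for $s>\frac{2(n-2)}{3n-4}$, and this was lowered to $s>\frac{4(n-2)}{7n-8}$ in \cite{ccl}. Recently Ma, Miao, Rosenzweig and Zheng \cite{mmrz} reached $s=0$. Their theorem covers all data with $\|u_0\|_{L^2}^2<M_*$, where
\[M_*=\infty\ \text{ if }\kappa=+1,\qquad M_*=\|Q\|_{L^2(\bbr^n)}^2\ \text{ if }\kappa=-1,\]
and $Q$ is a ground state of $\Delta Q-Q+(|x|^{-2}*Q^2)Q=0$. On tori, Hartree equations have been treated by means of Strichartz estimates which lose derivatives (for instance see \cite{bcm,na}). We prove that the periodic problem is globally well-posed at the critical regularity, in the same range of masses as the Euclidean one.

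\begin{thm}\label{gwp}
Let $n\ge3$, let $W$ satisfy \eqref{W}, and let $M<M_*$. For every $u_0\in L^2(\bbt^n)$ with $\|u_0\|_{L^2}^2\le M$, the problem \eqref{hartree} has a unique global solution $u$. It conserves mass, and
\begin{equation}\label{bound}
\int_{-T}^TP(u(t))\,dt\le C_M(1+T),\qquad T>0.
\end{equation}
Any two such solutions satisfy
\[\|u(t)-v(t)\|_{L^2}\le e^{C_M(1+|t|)}\|u(0)-v(0)\|_{L^2}.\]
The map $u_0\mapsto u$ is real analytic from $\{\|u_0\|_{L^2}^2<M_*\}$ to $C([-T,T];L^2)$, and $u$ is smooth if $u_0$ is smooth.
\end{thm}

\noindent Apart from completely integrable models on the circle, we know of no earlier well-posedness theorem in $L^2$ for a mass critical Schr\"odinger equation on a compact manifold, even for small data. The space $L^2$ cannot be replaced by $H^s$ with $s<0$ (Remark \ref{negative}). The next theorem shows that the mass threshold cannot be raised either.

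\begin{thm}\label{blowup}
Let $n\ge3$ and let $W$ satisfy \eqref{W} with $\kappa=-1$.

\noindent$(1)$ If a solution of \eqref{hartree} has a finite maximal existence time $T^*$, then for every $r>0$
\[\limsup_{t\uparrow T^*}\ \sup_{x_0}\int_{|x-x_0|<r}|u(t,x)|^2dx\ge M_*.\]

\noindent$(2)$ Suppose also that $W$ is even and smooth away from the origin, and that $W+|x|^{-2}$ is smooth near the origin. Then there is $\ep>0$ such that, for every $M\in(M_*,(1+\ep)M_*]$, some smooth solution of mass $M$ blows up in finite time.
\end{thm}

\noindent We do not treat the mass $M_*$ itself, and our constant $C_M$ is not explicit.

For large data we use the theorem of \cite{mmrz}, which is stated below as Theorem \ref{euclid}. The strategy of transferring a Euclidean theorem to the torus, together with the use of an extinction lemma, is due to Ionescu and Pausader \cite{ip}. As in Kwak \cite{kw} and Herr and Kwak \cite{hk}, we work with weak limits of the nonlinear solutions themselves. We conclude by counting. Each unit of $\int P(u)\,dt$ produces a Euclidean solution in the limit. One Euclidean solution accounts for boundedly many units, and different Euclidean solutions carry orthogonal portions of the mass.

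\smallskip

The paper is arranged as follows. Section 2 contains the bilinear interaction estimate and the proof of Theorem \ref{linear}. In Section 3 we develop the local theory and a concentration estimate. In Section 4 we prove Theorem \ref{gwp} and part (1) of Theorem \ref{blowup}, and in Section 5 we prove part (2). A standard transference lemma is proved in the appendix.

\smallskip

We use the following notation.

\smallskip

\noindent$\bullet$ $A\lesssim B$ stands for $A\le CB$, where $C$ may depend on $n$, $\Gamma$ and $W$. We write $A\sim B$ if $A\lesssim B\lesssim A$. The letters $N,L$ denote dyadic numbers $\ge1$.

\smallskip

\noindent$\bullet$ On $\bbt^n$ we write $f=\sum_{\xi\in\Gamma^*}\widehat f(\xi)e^{ix\cdot\xi}$, where $\Gamma^*=\prod_j(2\pi/\ell_j)\bbz$. On $\bbr^n$ we write $\widehat g(\xi)=\int e^{-ix\cdot\xi}g\,dx$. The periodization of $g$ is $\Pi g=\sum_{\gamma\in\Gamma}g(\cdot+\gamma)$.

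\smallskip

\noindent$\bullet$ For $a\in\bbz^n$ let $C_{N,a}=Na+[-N,N]^n$. We fix $0\le\psi\in C_0^\infty((-1,1)^n)$ with $\sum_{a\in\bbz^n}\psi(\cdot-a)=1$, and set $f_{N,a}=\psi(D/N-a)f$, where $D=-i\nabla$.

\smallskip

\noindent$\bullet$ In Sections 2 and 3, $I$ is a compact time interval with $|I|\le1$, and $L^p_I=L^p(I\times\bbt^n)$.

\section{Mixed norm interaction estimates for periodic waves}

We use \eqref{str} only with $p=7/2$, which is allowed because $n\ge3$. Interpolating it with $\|\schr f\|_{L^\infty}\le\|\widehat f\|_{\ell^1}$ by the Riesz--Thorin theorem, we get, for $\widehat f$ supported in $C_{N,a}$,
\begin{equation}\label{l4}
N^{-\frac{n-2}4}\|\schr f\|_{L^4_I}\lesssim N^{-\frac n{16}}\|\widehat f\|_{\ell^{16/9}}
\lesssim\Big(\frac{\#\operatorname{supp}\widehat f}{N^n}\Big)^{\frac1{16}}\|f\|_{L^2}.
\end{equation}
The next estimate follows from \eqref{l4} by the slab decomposition of Herr, Tataru and Tzvetkov \cite{htt1,htt2}. We include the short proof.

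\begin{prop}\label{bi}
Let $\widehat f$ and $\widehat g$ be supported in $C_{N,a}$ and $C_{N,b}$, with $a\ne b$. Then
\[\|\schr f\,\schr g\|_{L^2_I}^2\lesssim N^{n-2}\Big(\frac1{|a-b|}+\frac1N\Big)^{\frac18}\|f\|_{L^2}^2\|g\|_{L^2}^2.\]
\end{prop}

\begin{proof}
Let $e=(a-b)/|a-b|$ and $H=\max(N/|a-b|,1)$. Write $f=\sum_{j\in\bbz}f_j$, where $\widehat{f_j}$ is the restriction of $\widehat f$ to the slab $jH\le\xi\cdot e<(j+1)H$.

Suppose that $\xi,\xi'\in C_{N,a}$ and $\eta,\eta'\in C_{N,b}$ satisfy $\xi+\eta=\xi'+\eta'$. Then
\begin{align*}
|\xi|^2+|\eta|^2-|\xi'|^2-|\eta'|^2&=(\xi-\xi')\cdot(\xi+\xi'-\eta-\eta')\\
&=2N|a-b|\,(\xi-\xi')\cdot e+O(N^2).
\end{align*}
Since $N|a-b|H\ge N^2$, this has modulus at least $1$ if $\xi,\xi'$ lie in slabs $j,j'$ with $|j-j'|\ge C$.

Take a Schwartz function $\theta\ge1_I$ whose Fourier transform is supported in $(-1,1)$. The products $\schr f_j\,\schr g$ and $\schr f_{j'}\,\schr g$ are then orthogonal in $L^2(\theta\,dt\,dx)$ when $|j-j'|\ge C$. Hence, by the decay of $\theta$,
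\[\|\schr f\,\schr g\|_{L^2_I}^2\lesssim\sum_j\sup_{|I'|=1}\|\schr f_j\|_{L^4_{I'}}^2\|\schr g\|_{L^4_{I'}}^2.\]
Because $H\ge1$, each slab contains $O(N^{n-1}H)$ points of $\Gamma^*\cap C_{N,a}$. So by \eqref{l4} the sum is $O(N^{n-2}(H/N)^{1/8}\|f\|_{L^2}^2\|g\|_{L^2}^2)$.
\end{proof}

\subsection{The potential energy as a norm}
Fix an even Schwartz function $\omega\ge0$ on $\bbr^n$ with $\int\omega=1$ such that $\widehat\omega\ge0$, $\widehat\omega$ is supported in the unit ball, and $\omega(x)>0$ for $|x|\le\operatorname{diam}\bbt^n$. A multiple of $|\widehat\beta|^2$ will do, if $\beta\ge0$ is an even bump function with small support. Set
\[\omega_N=\Pi\big(N^n\omega(N\cdot)\big),\qquad w=\sum_NN^{2-n}\omega_N.\]
We have $\omega_N(x)\lesssim N^n(1+N|x|)^{-3}$, and $\omega_N(x)\gtrsim N^n$ when $N|x|\le\operatorname{diam}\bbt^n$. Also $\widehat{\omega_N}(\xi)=|\bbt^n|^{-1}\widehat\omega(\xi/N)$. Therefore
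\begin{equation}\label{w}
w(x)\sim|x|^{-2},\qquad\widehat w(\xi)\sim(1+|\xi|)^{2-n}.
\end{equation}
We define
\[B_N(f,g)=N^{2-n}\iint\omega_N(x-y)|f(x)|^2|g(y)|^2dx\,dy,\qquad B=\sum_NB_N,\]
and
\[\|f\|_{\mathcal Z}=B(f,f)^{\frac14},\qquad\|u\|_{Z(I)}=\Big(\int_I\|u(t)\|_{\mathcal Z}^4dt\Big)^{\frac14}.\]
Thus $\|f\|_{\mathcal Z}^4\sim P(f)$.

Since $\widehat{\omega_N}\ge0$, we have $B(f,g)\le\|f\|_{\mathcal Z}^2\|g\|_{\mathcal Z}^2$. With the Cauchy--Schwarz inequality this gives
\begin{equation}\label{holder}
\iint w(x-y)|f_1f_2|(x)\,|f_3f_4|(y)\,dx\,dy\le B(f_1,f_3)^{\frac12}B(f_2,f_4)^{\frac12}\le\prod_{j=1}^4\|f_j\|_{\mathcal Z}.
\end{equation}
Expanding $\|f+g\|_{\mathcal Z}^4$ and using \eqref{holder}, we see that $\|\cdot\|_{\mathcal Z}$ is a norm. By Fatou's lemma $Z(I)$ is a Banach space. The Hardy--Littlewood--Sobolev inequality gives
\begin{equation}\label{hls}
\|f\|_{\mathcal Z}\lesssim\|f\|_{L^{2n/(n-1)}}.
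\end{equation}

\subsection{Proof of Theorem \ref{linear}: Summation over the scales}
The function $\omega_N*(f_{N,a}\overline{f_{N,a'}})$ vanishes unless $|a-a'|\lesssim1$. Since $\omega_N\ge0$, it follows that $\omega_N*|f|^2\lesssim\sum_a\omega_N*|f_{N,a}|^2$. Hence
\[B_N(f,g)\lesssim\sum_{a,b}B_N(f_{N,a},g_{N,b}).\]
We also have
\begin{equation}\label{average}
\int_IB_N(u,v)\,dt=N^{2-n}\int_{\bbt^n}\omega_N(h)\,\|u(t,x)\,v(t,x-h)\|_{L^2_I}^2\,dh.
\end{equation}
For $A\ge4\sqrt n$ let
\[\mathcal R_A(u,v)=\sum_{N\ge A}\ \sum_{|a-b|\ge A}\int_IB_N(u_{N,a},v_{N,b})\,dt,\qquad
\mu_{N,a}(u)=N^{-\frac{n-2}4}\|u_{N,a}\|_{L^4_I}.\]
For $N<A$ we use $B_N(f,f)\lesssim N^2\|f\|_{L^2}^4$. For $N\ge A$ and $|a-b|<A$ we use $\int_IB_N(u_{N,a},u_{N,b})\,dt\le\mu_{N,a}(u)^2\mu_{N,b}(u)^2$, which follows from \eqref{average}. Thus, for every $u\in L^\infty(I;L^2)$,
\begin{equation}\label{split}
\|u\|_{Z(I)}^4\lesssim A^2|I|\,\|u\|_{L^\infty_tL^2_x}^4+\mathcal R_A(u,u)+A^n\sum_{N,a}\mu_{N,a}(u)^4.
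\end{equation}

\begin{lem}\label{sums}
For $f,g\in L^2(\bbt^n)$ and $A\ge4\sqrt n$,
\begin{align}
\mathcal R_A(\schr f,\schr g)&\lesssim A^{-\frac18}\|f\|_{L^2}^2\|g\|_{L^2}^2,\label{far}\\
\sum_{N,a}\mu_{N,a}(\schr f)^3&\lesssim\|f\|_{L^2}^3.\label{near}
\end{align}
\end{lem}

\begin{proof}
By \eqref{average} and Proposition \ref{bi}, the left side of \eqref{far} is at most a constant times
\[\sum_{N\ge A}\sum_{|a-b|\ge A}\big(N^{-\frac18}+|a-b|^{-\frac18}\big)\|f_{N,a}\|_{L^2}^2\|g_{N,b}\|_{L^2}^2.\]
The terms with $N^{-1/8}$ are acceptable, since $\sum_a\|f_{N,a}\|_{L^2}^2\le\|f\|_{L^2}^2$. For the other terms we use Plancherel's theorem. Given $\xi$, $\eta$ and $N$, there are $O(1)$ pairs $(a,b)$ with $\xi\in C_{N,a}$ and $\eta\in C_{N,b}$. If such a pair has $|a-b|\ge A$, then $|a-b|\sim|\xi-\eta|/N$. So these terms contribute at most a constant times
\[\sum_{\xi,\eta}|\widehat f(\xi)|^2|\widehat g(\eta)|^2\sum_{N\lesssim|\xi-\eta|/A}\Big(\frac N{|\xi-\eta|}\Big)^{\frac18}\lesssim A^{-\frac18}\|f\|_{L^2}^2\|g\|_{L^2}^2.\]

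For \eqref{near} we use a discrete form of an argument of Moyua, Vargas and Vega \cite{mvv} (see also \cite{bv}). Let $c=|\widehat f|$ and normalize $\|c\|_{\ell^2}=1$. Let $c_N^+$ be the restriction of $c$ to $\{c>N^{-n/2}\}$, and let $c_N^-=c-c_N^+$. By \eqref{l4},
\[\mu_{N,a}(\schr f)\lesssim\mu_{N,a}^++\mu_{N,a}^-,\qquad\mu_{N,a}^\pm\equiv N^{-\frac n{16}}\|c_N^\pm\|_{\ell^{16/9}(C_{N,a})}.\]
First,
\[\sum_{N,a}(\mu_{N,a}^+)^{\frac{16}9}\lesssim\sum_\xi c(\xi)^{\frac{16}9}\sum_{N^{-n/2}<c(\xi)}N^{-\frac n9}\lesssim\sum_\xi c(\xi)^2=1,\]
so the sum of the cubes is bounded as well. Next, H\"older's inequality gives $\mu_{N,a}^-\lesssim N^{n/6}\|c_N^-\|_{\ell^3(C_{N,a})}$. Hence
\[\sum_{N,a}(\mu_{N,a}^-)^3\lesssim\sum_{\xi:\,c(\xi)>0}c(\xi)^3\sum_{N^{n/2}\le1/c(\xi)}N^{\frac n2}\lesssim1.\qedhere\]
\end{proof}

Taking $A=4\sqrt n$ in \eqref{split} and using Lemma \ref{sums}, we obtain
\begin{equation}\label{zstr}
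\|\schr f\|_{Z(I)}\lesssim\|f\|_{L^2}.
\end{equation}
Now \eqref{main-est} follows from \eqref{w} and $B(f,g)\le\|f\|_{\mathcal Z}^2\|g\|_{\mathcal Z}^2$. By \eqref{w} and \eqref{holder} we also have $\|f\bar g\|_{H^{1-n/2}}^2\lesssim\|f\|_{\mathcal Z}^2\|g\|_{\mathcal Z}^2$, and this gives \eqref{mixed}. Theorem \ref{linear} is proved.

\section{Local well-posedness and concentration}

For $u\in C(I;L^2)$ put $g(t)=e^{-it\Delta}u(t)$ and
\[\|u\|_{X(I)}=\sup_{t\in I}\|g(t)\|_{L^2}+\sup_{t_0<\dots<t_J}\Big(\sum_j\|g(t_{j+1})-g(t_j)\|_{L^2}^{4/3}\Big)^{3/4},\]
where the $t_j$ range over $I$. The following lemma passes from free waves to $X(I)$. It is a form of the embedding $V^{4/3}\subset U^2$ (see \cite{hhk}), and a proof is given in the appendix.

\begin{lem}\label{transfer}
Let $\mathcal N:L^\infty(I;L^2)\to[0,\infty]$ be a lower semicontinuous seminorm such that $\mathcal N(\sum_j1_{I_j}u_j)^2\le\sum_j\mathcal N(u_j)^2$ for disjoint intervals $I_j$. If $\mathcal N(\schr f)\le\lambda\|f\|_{L^2}$ for all $f$, then $\mathcal N(u)\lesssim\lambda\|u\|_{X(I)}$.
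\end{lem}

\noindent The structural hypotheses hold for $\|u\|_{Z(I)}$, for $\|u_{N,a}\|_{L^{7/2}_I}$, for $(\sum\mu_{N,a}(u)^3)^{1/3}$, and for $\mathcal R_A(u,v)^{1/2}$ in either variable. Indeed, all the exponents are at least $2$, and Fatou's lemma gives the semicontinuity. In particular, \eqref{zstr} yields
\begin{equation}\label{zx}
\|u\|_{Z(I)}\lesssim\|u\|_{X(I)}.
\end{equation}

\subsection{Hartree type nonlinearity}

\begin{lem}\label{tri}
Let $u_1,u_2,u_3\in Z(I)$, $F=(W*(u_1\overline{u_2}))u_3$ and $t_0\in I$. Then
\begin{align}
\int_I\int|Fv|\,dx\,dt&\lesssim\|v\|_{Z(I)}\prod_{j=1}^3\|u_j\|_{Z(I)},\label{dual}\\
\Big\|\int_{t_0}^te^{i(t-t')\Delta}F(t')\,dt'\Big\|_{X(I)}&\lesssim\prod_{j=1}^3\|u_j\|_{Z(I)}.\label{duh}
\end{align}
\end{lem}

\begin{proof}
Since $|W|\lesssim w$, \eqref{dual} follows from \eqref{holder}. In particular $F\in L^1_I$, so the Duhamel integral is defined as a distribution. Taking $v=\schr f$ and using \eqref{zstr}, we get
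\[\Big\|\int_{I'}e^{-it\Delta}F\,dt\Big\|_{L^2}\lesssim\prod_j\|u_j\|_{Z(I')}\]
for every interval $I'\subset I$. This proves continuity in $L^2$. We raise the inequality to the power $4/3$ and sum over a partition of $I$ by H\"older's inequality. This gives \eqref{duh}.
\end{proof}

\begin{prop}\label{lwp}
For each $u_0\in L^2(\bbt^n)$ the problem \eqref{hartree} has a unique maximal solution $u$, and the following hold.

\noindent$(1)$ Mass is conserved. If the maximal time $T^*$ is finite, then $\|u\|_{Z([0,T^*))}=\infty$. The same is true for negative times.

\noindent$(2)$ On each compact interval $J\ni0$ of the lifespan, the map $u_0\mapsto u\in C(J;L^2)$ is defined and real analytic near $u_0$. If $u_0$ is smooth, so is $u$.

\noindent$(3)$ If $u,v$ are solutions on $J\ni0$ with $\|u\|_{Z(J)}^4+\|v\|_{Z(J)}^4\le R$, then
\[\|u-v\|_{C(J;L^2)}\le e^{C(1+|J|+R)}\|u(0)-v(0)\|_{L^2}.\]
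\end{prop}

\begin{proof}
By \eqref{zx} and \eqref{duh}, Duhamel's formula reads $u=\schr u_0+\mathcal T(u,u,u)$, where $\mathcal T$ is a bounded real trilinear map from $Z(I)^3$ to $Z(I)\cap C(I;L^2)$. By \eqref{zstr}, $\|\schr u_0\|_{Z(I)}$ is small when $I$ is short. So the contraction principle gives a solution.

On an interval where two solutions have small $Z$ norm, the same bounds control their difference in $Z\cap C_tL^2_x$ by a constant times the difference of the data. On such an interval the implicit function theorem also gives analytic dependence. Subdividing in time, we get uniqueness, (3), and the first assertion of (2).

If $u_0$ is smooth, then $h\mapsto u_0(\cdot+h)$ is a smooth map into $L^2$. The flow is analytic and commutes with translations, so $u\in C(J;H^s)$ for all $s$. By the equation, $u$ is smooth.

If $T^*$ and $\|u\|_{Z([0,T^*))}$ are both finite, then $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\uparrow T^*$ by Lemma \ref{tri}. The solution can then be continued, which is a contradiction.

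It remains to prove conservation of mass. Let $I=[t_1,t_2]$, $g=e^{-it\Delta}u$ and $F=(W*|u|^2)u$. Since $\operatorname{Im}\inp Fu=0$,
\[\|g(t_2)\|_{L^2}^2-\|g(t_1)\|_{L^2}^2=\|g(t_2)-g(t_1)\|_{L^2}^2+2\operatorname{Im}\int_I\inp F{\schr g(t_1)-u(t)}\,dt.\]
By Lemma \ref{tri} and \eqref{zx} the right side is $O(\|u\|_{Z(I)}^6)$. The quantity $\|u\|_{Z(I)}^4$ is additive in $I$. So, summing over finer and finer partitions, we see that the mass is constant.
\end{proof}

\begin{rem}\label{negative}
The cubic term $f\mapsto\mathcal T(\schr f,\schr f,\schr f)$ of the flow commutes with Galilean transformations. Fix a trigonometric polynomial $f$ for which it is not zero, and replace $f$ by $e^{ix\cdot\xi}f$ with large $\xi\in\Gamma^*$. Then the $H^s$ norms of the datum and of the cubic term are both comparable to $|\xi|^s$. So for $s<0$ the flow cannot be $C^3$ at the origin of $H^s$.
\end{rem}

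\subsection{Concentration}

\begin{prop}\label{refined}
Let $\|u\|_{X(I)}\le1$ and $A\ge4\sqrt n$. Then
\begin{gather}
\|u\|_{Z(I)}^4\lesssim A^2|I|+A^{-\frac18}+A^n\sup_{N,a}\mu_{N,a}(u),\label{ref1}\\
\mu_{N,a}(u)\lesssim\min\Big\{(N^2|I|)^{\frac14},\ \big(N^{-\frac n2}\|u_{N,a}\|_{L^\infty_I}\big)^{\frac18}\Big\}.\label{ref2}
\end{gather}
\end{prop}

\begin{proof}
Apply Lemma \ref{transfer} to \eqref{near}, and to \eqref{far} once in each variable. We get $\sum\mu_{N,a}(u)^3\lesssim1$ and $\mathcal R_A(u,u)\lesssim A^{-1/8}$. So \eqref{ref1} follows from \eqref{split}.

The first bound in \eqref{ref2} is Bernstein's inequality. For the second, \eqref{str} and Lemma \ref{transfer} give $\|u_{N,a}\|_{L^{7/2}_I}\lesssim N^{\frac n2-\frac{2(n+2)}7}$. We then use $\|\cdot\|_{L^4}\le\|\cdot\|_{L^{7/2}}^{7/8}\|\cdot\|_{L^\infty}^{1/8}$.
\end{proof}

\begin{cor}\label{bubble}
For each $M$ there is $c_0=c_0(M)\in(0,1)$ with the following property. Let $u$ be a solution on $I$ with mass at most $M$, and suppose that $\|u\|_{Z(I)}=1$ and $|I|\le c_0$. Then there are $N$, $a$ and $(t_0,x_0)\in I\times\bbt^n$ such that
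\[N^2|I|\ge c_0,\qquad|u_{N,a}(t_0,x_0)|\ge c_0N^{\frac n2}.\]
\end{cor}

\begin{proof}
By \eqref{duh}, $\|u\|_{X(I)}\le C(M^{1/2}+1)$. We apply Proposition \ref{refined} to $u$ divided by this bound. Taking first $A$ large and then $|I|$ small in \eqref{ref1}, we find $N,a$ with $\mu_{N,a}(u)\ge c(M)>0$. Both conclusions now follow from \eqref{ref2}.
\end{proof}

\section{Global well-posedness of the periodic Hartree equation}

At small scales \eqref{hartree} is modeled by
\begin{equation}\label{rn}
iU_s+\Delta U=\kappa(|y|^{-2}*|U|^2)U,\qquad(s,y)\in\bbr\times\bbr^n.
\end{equation}
Solutions of \eqref{rn} are understood in the sense of Duhamel's formula, and they belong to $C_sL^2_y\cap L^{2(n+2)/n}_{s,y}$ on compact time intervals. We quote the main theorem of \cite{mmrz}, with the uniform bound which is stated after it.

\begin{thm}[\cite{mmrz}]\label{euclid}
Let $n\ge3$ and $m<M_*$. Every solution of \eqref{rn} with mass at most $m$ extends to a global solution, and $\|U\|_{L^{2(n+2)/n}(\bbr\times\bbr^n)}\le C(m)$.
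\end{thm}

Let $S(J)=L^4(J;L^{2n/(n-1)}(\bbr^n))$, which is an admissible Strichartz space. Since $2(n+2)/n<4$, interpolation with $L^\infty_sL^2_y$ shows that these solutions satisfy
\begin{equation}\label{lambda}
\|U\|_{S(\bbr)}\le\Lambda(m)<\infty.
\end{equation}
From this we derive the following bound for short times.

\begin{prop}\label{short}
Let $M<\infty$, $m<M_*$ and $r>0$. There are $J_0=J_0(M,m)$ and $\delta=\delta(M,m,r)>0$ with the following property. If $u$ is a solution of \eqref{hartree} on a compact interval $I$ with $|I|\le\delta$, and
\begin{equation}\label{localmass}
\|u(t)\|_{L^2}^2\le M,\qquad\sup_{x_0}\int_{|x-x_0|<r}|u(t,x)|^2dx\le m\qquad(t\in I),
\end{equation}
then $\|u\|_{Z(I)}^4\le J_0$.
\end{prop}

Assume this for the moment. If $M<M_*$, conservation of mass gives \eqref{localmass} with $m=M$. Hence $\|u\|_{Z(J)}^4\le J_0(1+|J|/\delta)$ on every compact interval $J$ of the lifespan. Theorem \ref{gwp} now follows from Proposition \ref{lwp}.

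If part (1) of Theorem \ref{blowup} failed for some $r$, then \eqref{localmass} would hold near $T^*$ with some $m<M_*$. The $Z$ norm would be finite up to $T^*$, contrary to Proposition \ref{lwp}. So it remains to prove Proposition \ref{short}.

\smallskip

We shall argue by contradiction, and so we study sequences of solutions. In the rest of this section $u_k$ is a solution on $I_k=[0,\delta_k]$, and
\begin{equation}\label{seq}
\delta_k\to0,\qquad\|u_k(0)\|_{L^2}^2\le M,\qquad\sup_k\|u_k\|_{Z(I_k)}<\infty.
\end{equation}
We continue $u_k$ by the free flow on both sides of $I_k$. By \eqref{duh}, the sequence is then bounded in $X([-\frac12,\frac12])$.

A \emph{frame} is a sequence $(N_k,\xi_k,t_k,x_k)$ with $N_k\to\infty$, $\xi_k\in N_k\bbz^n$, $t_k\in I_k$ and $x_k\in\bbr^n$. It defines the Euclidean symmetries
\[T_kv(t,x)=N_k^{\frac n2}e^{i\xi_k\cdot(x-x_k)-i|\xi_k|^2(t-t_k)}\,v\big(N_k^2(t-t_k),\,N_k(x-x_k-2(t-t_k)\xi_k)\big).\]
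Regarding $u_k$ as a periodic function on $\bbr^n$, we put $v_k=T_k^{-1}u_k$. This function does not change if an element of $\Gamma$ is added to $x_k$.

Let $\mathcal D=\{g:\widehat g\in C_0^\infty(\bbr^n)\}$. For $g\in\mathcal D$, Poisson summation shows that $\Phi_kg\equiv\Pi T_k(e^{is\Delta}g)$ is the periodic free wave
\begin{equation}\label{phi}
\Phi_kg(t,x)=\frac{N_k^{-n/2}}{|\bbt^n|}\sum_{\xi\in\Gamma^*}\widehat g\Big(\frac{\xi-\xi_k}{N_k}\Big)e^{i\xi\cdot(x-x_k)-i|\xi|^2(t-t_k)}.
\end{equation}
By convergence of Riemann sums, $\|\Phi_kg(t)\|_{L^2(\bbt^n)}\to\|g\|_{L^2(\bbr^n)}$. Unfolding the periodization gives
\begin{equation}\label{unfold}
\inp{u_k(t)}{\Phi_kg(t)}_{\bbt^n}=\inp{v_k(s)}{e^{is\Delta}g}_{\bbr^n},\qquad s=N_k^2(t-t_k).
\end{equation}
By Duhamel's formula, \eqref{dual} and \eqref{seq}, we have for $t'<t''$
\begin{equation}\label{change}
\big|\inp{u_k(t'')}{\Phi_kg(t'')}-\inp{u_k(t')}{\Phi_kg(t')}\big|\le C\|\Phi_kg\|_{Z([t',t'']\cap I_k)},
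\end{equation}
where $C$ does not depend on $k$ or $g$.

\begin{prop}\label{limit}
Assume \eqref{seq} and fix a frame. Along a subsequence, the intervals $N_k^2(I_k-t_k)$ converge to a possibly unbounded interval $\widetilde I\ni0$, and there is $U\in C(\bbr;L^2(\bbr^n))$ with the following properties.

\noindent$(1)$ $v_k\to U$ in $L^2_{loc}(\bbr^{1+n})$. For every $s$, $v_k(s)\to U(s)$ in $\mathcal S'$ and weakly in $L^2_{loc}$.

\noindent$(2)$ $U$ solves \eqref{rn} on $\widetilde I$ and is a free wave on each side of $\widetilde I$.

\noindent$(3)$ The limit $U_+=\lim_{s\to\infty}e^{-is\Delta}U(s)$ exists in $L^2$, $\|U_+\|_{L^2}=\|U(0)\|_{L^2}$, and
\[\inp{u_k(\delta_k)}{\Phi_kg(\delta_k)}\to\inp{U_+}g\qquad\text{for all }g\in\mathcal D.\]
\end{prop}

\subsection{Preliminary estimates}
Let $\beta$ be supported in $B(0,R)$, with $\|\beta\|_{C^1}\le R$. For $0<|t|\le1$ and $x,\xi_0\in\bbr^n$ we have
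\begin{equation}\label{vdc}
N^{-n}\Big|\sum_{\xi\in\Gamma^*}\beta\Big(\frac{\xi-\xi_0}N\Big)e^{i(x\cdot\xi-t|\xi|^2)}\Big|\le C_R\big(|t|^{\frac12}+(N^2|t|)^{-\frac12}\big).
\end{equation}
Indeed, van der Corput's second derivative test \cite[Theorem 2.2]{gk} bounds the sum of $e^{i(x_1\xi_1-t\xi_1^2)}$ over $O(N)$ consecutive values of $\xi_1$ by $C(N|t|^{1/2}+|t|^{-1/2})$. We then sum by parts in $\xi_1$ and sum trivially in the other variables.

The first consequence is an extinction lemma (cf.\ \cite{ip}).

\begin{lem}\label{extinct}
Let $g\in\mathcal D$ and $I_{k,K}=I_k\cap[t_k+KN_k^{-2},\infty)$. Then
\[\lim_{K\to\infty}\limsup_{k\to\infty}\|\Phi_kg\|_{Z(I_{k,K})}=0.\]
\end{lem}

\begin{proof}
Constants here may depend on $g$. Put $\sigma=\delta_k^{1/2}+K^{-1/2}$. By \eqref{phi} and \eqref{vdc}, $|\Phi_kg|\lesssim\sigma N_k^{n/2}$ on $I_{k,K}\times\bbt^n$. The same bound holds for each piece $(\Phi_kg)_{L,b}$, because the multipliers are uniformly bounded on $L^\infty$. Counting terms in \eqref{phi} also gives $|(\Phi_kg)_{L,b}|\lesssim L^nN_k^{-n/2}$. The geometric mean of these two bounds is
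\[L^{-\frac n2}|(\Phi_kg)_{L,b}|\lesssim\sigma^{\frac12}.\]
Proposition \ref{refined} now gives $\|\Phi_kg\|_{Z(I_{k,K})}^4\lesssim A^2\delta_k+A^{-1/8}+A^n\sigma^{1/16}$. Let $k$, $K$ and $A$ tend to infinity in this order.
\end{proof}

For two frames $(N_k,\xi_k,t_k,x_k)$ and $(N_k',\xi_k',t_k',x_k')$ we define
\begin{equation}\label{dist}
\begin{aligned}
d_k={}&\Big|\log\frac{N_k}{N_k'}\Big|+\frac{|\xi_k'-\xi_k|}{N_k}+N_k^2|t_k'-t_k|\\
&+N_k\operatorname{dist}\big(x_k'-x_k-2(t_k'-t_k)\xi_k,\Gamma\big).
\end{aligned}
\end{equation}

\begin{lem}\label{orth}
If $d_k\to\infty$, then $\inp{\Phi_kg(t)}{\Phi_k'g'(t)}\to0$ for all $g,g'\in\mathcal D$.
\end{lem}

\begin{proof}
The inner product does not depend on $t$. It equals
\[\frac{(N_kN_k')^{-n/2}}{|\bbt^n|}\sum_\xi\widehat g\Big(\frac{\xi-\xi_k}{N_k}\Big)\overline{\widehat{g'}\Big(\frac{\xi-\xi_k'}{N_k'}\Big)}e^{i\xi\cdot(x_k'-x_k)-i|\xi|^2(t_k'-t_k)}.\]
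Suppose that it stays away from zero along a subsequence. The sum has $O(\min(N_k,N_k')^n)$ nonzero terms, so $N_k\sim N_k'$. It has at least one, so $|\xi_k-\xi_k'|\lesssim N_k$. Since $|t_k'-t_k|\le\delta_k\to0$, \eqref{vdc} forces $N_k^2|t_k'-t_k|\lesssim1$.

At time $t_k'$ both waves are therefore bounded by $CN_k^{n/2}(1+N_k|x-z|)^{-n-1}$ on $\bbt^n$. Here $z=x_k+2(t_k'-t_k)\xi_k$ for the first wave and $z=x_k'$ for the second. Hence the last term of $d_k$ is bounded too, which contradicts $d_k\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{limit}}
In this proof constants may depend on the bounds in \eqref{seq}. The function $|v_k(s)|^2$ is $N_k\Gamma$-periodic, with integral at most $M$ over a period cell. So, for each $R$ and all large $k$,
\begin{equation}\label{uloc}
\sup_{s,y}\|v_k(s)\|_{L^2(B(y,R))}^2\le M.
\end{equation}
Fix an even $\chi\in C_0^\infty(\bbr^n)$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. For large integers $A$ put $v_k^A=\chi(D/A)v_k$.

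\smallskip

\noindent\textbf{Step 1. Low frequencies.}
Define $g_{s,y}\in\mathcal D$ by $\widehat{g_{s,y}}(\eta)=e^{is|\eta|^2-iy\cdot\eta}\chi(\eta/A)$. By \eqref{unfold},
\[v_k^A(s,y)=\inp{u_k(t)}{\Phi_kg_{s,y}(t)},\qquad t=t_k+sN_k^{-2}.\]
By \eqref{phi}, the map $(s,y)\mapsto\Phi_kg_{s,y}(t)\in L^2$ is bounded and Lipschitz, uniformly in $k$ and $t$. By \eqref{hls} and Bernstein's inequality, $\|\Phi_kg_{s,y}\|_{Z(J)}\le C_A(N_k^2|J|)^{1/4}$ for every interval $J$. With \eqref{change}, this shows that the $v_k^A$ are uniformly bounded and equicontinuous in $(s,y)$. We pass to a subsequence along which $v_k^A$ converges locally uniformly for each $A$.

If $g\in\mathcal D$ and $A$ is large, then $\inp{v_k(s)}g=\inp{v_k^A(s)}g$. So this converges to a continuous function of $s$. By \eqref{uloc} and the density of $\mathcal D$ in $\mathcal S$, $v_k(s)$ converges in $\mathcal S'$ and weakly in $L^2_{loc}$. The limit $U(s)$ has mass at most $M$ and is weakly continuous in $s$.

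\smallskip

\noindent\textbf{Step 2. High frequencies.}
Let $\Omega\subset\bbr^{1+n}$ be compact. Choose $g\in\mathcal D$, with $\widehat g$ supported in a small ball about the origin, such that $|e^{is\Delta}g|\ge2$ on $\Omega$. Then $|T_k^{-1}\Phi_kg|\ge1$ on $\Omega$ for large $k$. Let $I=[-\frac12,\frac12]$ and $P^>=1-\chi((D-\xi_k)/(AN_k))$. A change of variables gives, for large $k$,
\[\|v_k-v_k^A\|_{L^2(\Omega)}\le\mathcal N(u_k),\qquad\mathcal N(u)\equiv N_k^{1-\frac n2}\|(P^>u)\,\Phi_kg\|_{L^2_I}.\]
The frequencies of $\Phi_kg$ lie in $C_{N_k,a}$ with $a=\xi_k/N_k$. The products $(P^>u)_{N_k,b}\,\Phi_kg$ have boundedly overlapping spatial Fourier supports as $b$ varies, and they vanish unless $|a-b|\ge A/2$. So Proposition \ref{bi} gives
\[\mathcal N(\schr f)\le C_\Omega(A^{-1}+N_k^{-1})^{\frac1{16}}\|f\|_{L^2}.\]
By Lemma \ref{transfer}, $\limsup_k\|v_k-v_k^A\|_{L^2(\Omega)}\le C_\Omega A^{-1/16}$. Together with Step 1 this proves (1).

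\smallskip

\noindent\textbf{Step 3. The limit equation.}
We may assume that the endpoints of $\widetilde I_k=N_k^2(I_k-t_k)$ converge in $[-\infty,\infty]$. Let $W_k(z)=N_k^{-2}W(z/N_k)$ on the period cell $N_k\prod_j[-\ell_j/2,\ell_j/2)$, and $W_k=0$ elsewhere. Then, in the sense of distributions on $\bbr^{1+n}$,
\[i\partial_sv_k+\Delta v_k=1_{\widetilde I_k}(W_k*|v_k|^2)v_k.\]
By \eqref{W}, $|W_k(z)|\lesssim|z|^{-2}$, and $W_k\to\kappa|z|^{-2}$ locally uniformly away from the origin. By scaling, for each $R$ and all large $k$,
\begin{equation}\label{fatou}
\int_{\widetilde I_k}\iint_{|y|,|y'|<R}\frac{|v_k(s,y)|^2|v_k(s,y')|^2}{|y-y'|^2}\,dy\,dy'ds\lesssim\|u_k\|_{Z(I_k)}^4\lesssim1,
\end{equation}
with constants independent of $R$. By Fatou's lemma, the corresponding integral of $U$ over $\widetilde I\times\bbr^{2n}$ is finite.

We test the nonlinearity against $\varphi\in C_0^\infty(\bbr^{1+n})$ and split the convolution according to the size of $z$. By the Cauchy--Schwarz inequality, \eqref{fatou} and \eqref{uloc}, the part $|z|<\ep$ is at most
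\[C\Big(\int\!\!\iint_{|z|<\ep}|z|^{-2}|v_k(s,y-z)|^2|\varphi(s,y)|^2dz\,dy\,ds\Big)^{\frac12}\le C_\varphi\ep^{\frac{n-2}2}.\]
The part $|z|>1/\ep$ is at most $C_\varphi\ep^2$, because $W_k$ is supported in one period cell. The same two bounds hold for $U$. The potentials coming from $\ep\le|z|\le1/\ep$ are uniformly bounded, and by (1) they converge in $L^1_{loc}$, hence in $L^2_{loc}$. So that part converges to the corresponding part for $U$. Letting $\ep\to0$, we obtain
\[iU_s+\Delta U=G\equiv1_{\widetilde I}\,\kappa(|y|^{-2}*|U|^2)U.\]

The inequalities \eqref{holder} and \eqref{hls} also hold on $\bbr^n$ for the positive definite kernel $|y|^{-2}$. By duality they show that $G\in L^{4/3}(\bbr;L^{2n/(n+1)})$. Since $U$ is bounded and weakly continuous in $L^2$, it is given by Duhamel's formula. The Euclidean Strichartz estimates then show that $U\in C(\bbr;L^2)\cap L^{2(n+2)/n}_{s,y}$ and that $U_+$ exists. This proves (2). Conservation of mass for \eqref{rn} gives $\|U_+\|_{L^2}=\|U(0)\|_{L^2}$.

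\smallskip

\noindent\textbf{Step 4. The outgoing wave.}
Let $h_k(t)=\inp{u_k(t)}{\Phi_kg(t)}$, which is constant for $t\ge\delta_k$. By \eqref{unfold} and (1),
\[h_k(t_k+KN_k^{-2})\to\inp{e^{-iK\Delta}U(K)}g\]
for each $K>0$. By \eqref{change}, $|h_k(\delta_k)-h_k(t_k+KN_k^{-2})|\lesssim\|\Phi_kg\|_{Z(I_{k,K})}$. We let $k\to\infty$ and then $K\to\infty$, and use Lemma \ref{extinct}. This proves (3) and completes the proof of Proposition \ref{limit}.

\subsection{Proof of Proposition \ref{short}}
Let $J_0$ be a positive integer for which no $\delta$ works. We show that $J_0$ is bounded in terms of $M$ and $m$.

After translating and shortening the intervals, we have solutions $u_k$ on $I_k=[0,\delta_k]$, with $\delta_k\to0$, which satisfy \eqref{localmass} and $\|u_k\|_{Z(I_k)}^4=J_0$. Split $I_k$ into consecutive intervals $I_k^1,\dots,I_k^{J_0}$ with $\|u_k\|_{Z(I_k^j)}=1$.

Define $g_0\in\mathcal D$ by $\widehat{g_0}=\psi$. Corollary \ref{bubble}, with \eqref{phi} and \eqref{unfold}, gives for each $j$ parameters $(N_k^j,\xi_k^j,t_k^j,x_k^j)$ with $\xi_k^j\in N_k^j\bbz^n$ and
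\begin{equation}\label{frames}
t_k^j\in I_k^j,\qquad(N_k^j)^2|I_k^j|\ge c_0,\qquad|\inp{v_k^j(0)}{g_0}|\ge c_0.
\end{equation}
They form a frame, because $\delta_k\to0$ forces $N_k^j\to\infty$. Let $U^j$ and $\widetilde I^j$ be given by Proposition \ref{limit}, along a common subsequence. By \eqref{localmass} and weak convergence, $U^j$ has mass at most $m$. Hence \eqref{lambda} and \eqref{frames} give
\begin{equation}\label{two}
\|U^j\|_{S(\widetilde I^j)}\le\Lambda(m),\qquad|\inp{U^j(0)}{g_0}|\ge c_0.
\end{equation}
We may also assume that, for all $i$ and $j$, the intervals $(N_k^i)^2(I_k^j-t_k^i)$ converge to a possibly empty interval $E^{ij}\subset\widetilde I^i$. For fixed $i$ these intervals have disjoint interiors.

We claim that
\begin{equation}\label{lower}
\|U^j\|_{S(E^{jj})}\ge c_1=c_1(M)>0.
\end{equation}
By \eqref{frames}, $0\in E^{jj}$ and $|E^{jj}|\ge c_0$. For $s\in E^{jj}$, Duhamel's formula and the Strichartz estimate give
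\[|\inp{U^j(s)}{e^{is\Delta}g_0}|\ge c_0-C\|U^j\|_{S(E^{jj})}^3.\]
If the last term is at least $c_0/2$, then \eqref{lower} holds. Otherwise H\"older's inequality gives $\|U^j(s)\|_{L^{2n/(n-1)}}\gtrsim c_0$ on $E^{jj}\cap[-1,1]$. This interval has length at least $c_0$, so \eqref{lower} holds again.

Let $d_k^{ij}$ be the quantity \eqref{dist}, with frame $i$ unprimed and frame $j$ primed. Passing to a subsequence, we may assume that each $d_k^{ij}$ is bounded or tends to infinity. We go through $j=1,\dots,J_0$ in order, and select $j$ if $d_k^{ij}\to\infty$ for every $i$ selected before. Let $\mathcal J$ be the set of selected indices. For every $j$ there is then an $i\in\mathcal J$ such that $d_k^{ij}$ is bounded. We say that $j$ is attached to this $i$.

\smallskip

\noindent\textbf{The number of indices attached to $i$.}
Let $j$ be attached to $i$. After adding elements of $\Gamma$ to $x_k^j$ and passing to a subsequence, the parameters
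\begin{gather*}
\lambda_k=N_k^i/N_k^j,\qquad\zeta_k=(\xi_k^j-\xi_k^i)/N_k^i,\qquad s_k=(N_k^i)^2(t_k^j-t_k^i),\\
y_k=N_k^i\big(x_k^j-x_k^i-2(t_k^j-t_k^i)\xi_k^i\big)
\end{gather*}
converge, and $\lim\lambda_k>0$. By the definition of $T_k$,
\[|v_k^j(s,y)|=\lambda_k^{\frac n2}\big|v_k^i(s_k+\lambda_k^2s,\ y_k+\lambda_ky+2\lambda_k^2s\zeta_k)\big|.\]
Both sequences converge in $L^2_{loc}$. So $|U^j|$ and $|U^i|$ are related by the limiting change of variables. This change of variables preserves the $S$ norm and maps $E^{jj}$ onto $E^{ij}$. Thus $\|U^i\|_{S(E^{ij})}\ge c_1$ by \eqref{lower}. Summing fourth powers and using \eqref{two}, we see that at most $(\Lambda(m)/c_1)^4$ indices are attached to $i$.

\smallskip

\noindent\textbf{The number of selected indices.}
By \eqref{two}, $\|U_+^i\|_{L^2}\ge2c_2$, where $c_2=c_0/(2\|g_0\|_{L^2})$. For $i\in\mathcal J$ choose $g^i\in\mathcal D$ with $\|g^i\|_{L^2}=1$ and $|\inp{U_+^i}{g^i}|\ge c_2$. By Lemma \ref{orth}, the Gram matrix of the functions $\Phi_k^ig^i(\delta_k)$, $i\in\mathcal J$, tends to the identity. Bessel's inequality and part (3) of Proposition \ref{limit} give
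\[c_2^2\,\#\mathcal J\le\lim_{k\to\infty}\sum_{i\in\mathcal J}|\inp{u_k(\delta_k)}{\Phi_k^ig^i(\delta_k)}|^2\le M.\]

\smallskip

Combining the two counts, we get $J_0\le Mc_2^{-2}(\Lambda(m)/c_1)^4$. The right side depends only on $M$ and $m$. So Proposition \ref{short} holds with any larger integer $J_0$.

\section{Blowup above the ground state}

In this section we prove part (2) of Theorem \ref{blowup}. We use a localized form of Glassey's virial argument \cite{gl}, as Ogawa and Tsutsumi \cite{ogt} did on the circle. We also use the sharp inequality (see \cite[Section 2]{mmrz})
\begin{equation}\label{gn}
\iint_{\bbr^n\times\bbr^n}\frac{|f(x)|^2|f(y)|^2}{|x-y|^2}\,dx\,dy\le\frac2{M_*}\|f\|_{L^2}^2\|\nabla f\|_{L^2}^2,\qquad f\in H^1(\bbr^n),
\end{equation}
in which equality holds for $f=Q$.

Fix $r_0<\frac14\min_j\ell_j$, and let $\ep\in(0,\frac15)$ be a number to be chosen. Let $u$ be a smooth solution which is even in $x$ and has mass at most $(1+\ep)M_*$. Write $\rho=|u|^2$, $K=\|\nabla u(t)\|_{L^2}^2$ and $P=P(u(t))$. Since $W$ is even, the energy
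\[E=K+\tfrac12\int(W*\rho)\rho\,dx=K-\tfrac12P+O(1)\]
is conserved. Hardy's inequality on the torus reads
\begin{equation}\label{hardy}
\sup_y\int_{\bbt^n}|x-y|^{-2}|f(x)|^2dx\lesssim\|f\|_{H^1}^2,
\end{equation}
and it gives $P\lesssim K+1$. We assume that $-E$ is large, depending on $\ep$. Then at all times
\begin{equation}\label{kp}
|E|\lesssim K\le\tfrac12P.
\end{equation}

Let $F$ be a smooth concave function on $[0,\infty)$ which is constant on $[r_0^2,\infty)$, with $F(0)=0$, $F'(0)=1$ and $F''(0)<0$. Then $\phi(x)=F(|x|^2)$ is smooth on $\bbt^n$, and for some $c>0$
\begin{equation}\label{weight}
\phi\ge c|x|^2,\qquad c|x|^2\,\mathrm{Id}\le2\,\mathrm{Id}-\nabla^2\phi\le c^{-1}|x|^2\,\mathrm{Id}.
\end{equation}
We study $Y(t)=\int\phi\rho\,dx$.

\begin{lem}\label{center}
There is $Y_0>0$ with the following property. If $Y(t)\le Y_0$, then
\[\int_{|x|>2r}\rho(t,x)\,dx\le3\ep M_*\qquad\text{for some }r\le C_\ep K^{-\frac12}.\]
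\end{lem}

\begin{proof}
Choose $\beta\in C_0^\infty(B(0,1))$ with $0\le\beta\le1$ and $0<\int\beta^2\le(1+\ep)\int\beta^4$. For $r\le r_0$ and $z\in\bbt^n$, let $\beta_z=\beta((\cdot-z)/r)$ and $m(r)=\max_z\int_{B(z,r)}\rho$. We have
\begin{align*}
\int\beta_z(x)^2\beta_z(y)^2dz&=r^n\!\int\beta^4-\frac12\int\big(\beta_z(x)^2-\beta_z(y)^2\big)^2dz\\
&\ge r^n\Big(\int\beta^4-C_\ep\frac{|x-y|^2}{r^2}\Big),\\
\int\|\nabla(\beta_zu)\|_{L^2}^2dz&=r^n\Big(K\int\beta^2+r^{-2}\|u\|_{L^2}^2\int|\nabla\beta|^2\Big).
\end{align*}
We apply \eqref{gn} to $\beta_zu$ and integrate in $z$. With \eqref{kp} this gives
\[K\le\tfrac12P\le(1+\ep)\frac{m(r)}{M_*}K+C_\ep'r^{-2}.\]
Take $r^2=C_\ep'/(\ep K)$. By \eqref{kp} we have $r\le r_0/2$, since $-E$ is large. We obtain $m(r)\ge(1-2\ep)M_*$.

Let $B(z,r)$ be a ball which carries the mass $m(r)$. If $Y_0$ is small, \eqref{weight} forces $|z|\le r_0$. Since $u$ is even, $B(-z,r)$ carries the same mass. The two balls must meet, because $2(1-2\ep)>1+\ep$. Hence $|z|\le r$, and the lemma follows.
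\end{proof}

\begin{proof}[Proof of $(2)$ of Theorem \ref{blowup}]
The virial identity for smooth solutions is
\begin{align*}
Y''={}&4\int\nabla^2\phi(\nabla u,\nabla\bar u)\,dx-\int\rho\,\Delta^2\phi\,dx\\
&-\iint\big(\nabla\phi(x)-\nabla\phi(y)\big)\cdot\nabla W(x-y)\,\rho(x)\rho(y)\,dx\,dy.
\end{align*}
The last kernel is $O(|x-y|^{-2})$, so the identity is justified by cutting off $W$ near the origin and passing to the limit.

Near the origin $\nabla W(z)=2z|z|^{-4}+O(1)$. By \eqref{weight}, the kernel therefore equals $4|x-y|^{-2}+O(|x|^2|x-y|^{-2})+O(1)$. Hence
\begin{equation}\label{virial}
Y''\le8E-4c\int|x|^2|\nabla u|^2dx+C\iint\frac{|x|^2\rho(x)\rho(y)}{|x-y|^2}\,dx\,dy+C,
\end{equation}
where $c$ and $C$ do not depend on $\ep$.

Suppose that $Y(t)\le Y_0$, and take $r$ from Lemma \ref{center}. If $|y|\le2r$, then $|x|^2\le2|x-y|^2+8r^2$. So this part of the double integral is at most $C+8r^2P\le C_\ep$. For $|y|>2r$ we apply \eqref{hardy} to $f=|x|u$. That part is at most
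\[C\ep\Big(\int|x|^2|\nabla u|^2dx+1\Big).\]
We now fix $\ep$ so small that the integral here is absorbed by the negative term in \eqref{virial}. It follows that, if $-E$ is large,
\begin{equation}\label{concave}
Y''(t)\le8E+C_\ep\le-1\qquad\text{whenever }Y(t)\le Y_0.
\end{equation}

Let $M_*<M\le(1+\ep)M_*$. Since $Q$ gives equality in \eqref{gn}, the function $(M/M_*)^{1/2}Q$ has negative Euclidean energy. By approximation, so does some real, even $g\in C_0^\infty(\bbr^n)$ of mass $M$. Take $u_0=\Pi(N^{n/2}g(N\cdot))$ with $N$ large. The solution is smooth and even by Proposition \ref{lwp}, and it has mass $M$. Also
\[E\le-c_gN^2+O(1),\qquad Y(0)=O(N^{-2}),\qquad Y'(0)=0,\]
with $c_g>0$. By \eqref{concave} and continuity, $Y(t)\le Y(0)-t^2/2$ throughout the lifespan. Since $Y\ge0$, the lifespan is bounded.
\end{proof}

\section*{Appendix}

\subsection*{Proof of Lemma \ref{transfer}}
Let $\|u\|_{X(I)}=1$ and $g=e^{-it\Delta}u$. Fix $j\ge0$. Put $t_0=\min I$, and let $t_{l+1}$ be the first time after $t_l$ at which $\|g(t)-g(t_l)\|_{L^2}=2^{-j}$. By the definition of the norm, this process stops after at most $2^{4j/3}$ steps. Let $g_j$ be the step function which equals $g(t_l)$ from $t_l$ up to the next stopping time, or up to the end of $I$. Then $\|g-g_j\|_{L^\infty_tL^2_x}\le2^{-j}$.

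The function $g_{j+1}-g_j$ has $O(2^{4j/3})$ steps, and each of its values has norm $O(2^{-j})$. By the hypotheses,
\[\mathcal N\big(\schr(g_{j+1}-g_j)\big)\lesssim\lambda\,2^{\frac{2j}3}2^{-j},\qquad\mathcal N(\schr g_0)\lesssim\lambda.\]
Summing in $j$ and using lower semicontinuity, we get $\mathcal N(u)\lesssim\lambda$.

\begin{thebibliography}{99}

\bibitem{bv} P. B\'egout and A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. \textbf{359} (2007), 5257--5282.

\bibitem{bcm} D. G. Bhimani, S. R. Choudhary and S. S. Mondal, \emph{Refined Strichartz estimates and their orthonormal counterparts for Schr\"odinger equations on torus}, arXiv:2601.20515.

\bibitem{bo} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I}, Geom. Funct. Anal. \textbf{3} (1993), 107--156.

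\bibitem{bd} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015), 351--389.

\bibitem{ccl} M. Chae, Y. Cho and S. Lee, \emph{Mixed norm estimates of Schr\"odinger waves and their applications}, Comm. Partial Differential Equations \textbf{35} (2010), 906--943.

\bibitem{ck} M. Chae and S. Kwon, \emph{Global well-posedness for the $L^2$ critical Hartree equation on $\bbr^n$, $n\ge3$}, arXiv:0806.1373.

\bibitem{gl} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. \textbf{18} (1977), 1794--1797.

\bibitem{gk} S. W. Graham and G. Kolesnik, \emph{Van der Corput's method of exponential sums}, Cambridge University Press, 1991.

\bibitem{hhk} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 917--941.

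\bibitem{hk} S. Herr and B. Kwak, \emph{Global well-posedness of the cubic nonlinear Schr\"odinger equation on $\bbt^2$}, arXiv:2502.17073.

\bibitem{htt1} S. Herr, D. Tataru and N. Tzvetkov, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\bbt^3)$}, Duke Math. J. \textbf{159} (2011), 329--349.

\bibitem{htt2} S. Herr, D. Tataru and N. Tzvetkov, \emph{Strichartz estimates for partially periodic solutions to Schr\"odinger equations in $4d$ and applications}, J. Reine Angew. Math. \textbf{690} (2014), 65--78.

\bibitem{ip} A. D. Ionescu and B. Pausader, \emph{The energy-critical defocusing NLS on $\bbt^3$}, Duke Math. J. \textbf{161} (2012), 1581--1612.

\bibitem{kv} R. Killip and M. Vi\c san, \emph{Scale invariant Strichartz estimates on tori and applications}, Math. Res. Lett. \textbf{23} (2016), 445--472.

\bibitem{ki} N. Kishimoto, \emph{Remark on the periodic mass critical nonlinear Schr\"odinger equation}, arXiv:1203.6375.

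\bibitem{kw} B. Kwak, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equations on $\bbt^d$}, arXiv:2411.18163.

\bibitem{kk} B. Kwak and S. Kwon, \emph{Critical local well-posedness of the nonlinear Schr\"odinger equation on the torus}, arXiv:2411.17147.

\bibitem{mmrz} Z. Ma, C. Miao, M. Rosenzweig and J. Zheng, \emph{Global well-posedness and scattering for mass-critical Hartree equation}, arXiv:2609.28454.

\bibitem{mxz} C. Miao, G. Xu and L. Zhao, \emph{Global well-posedness and scattering for the mass-critical Hartree equation with radial data}, J. Math. Pures Appl. \textbf{91} (2009), 49--79.

\bibitem{mvv} A. Moyua, A. Vargas and L. Vega, \emph{Restriction theorems and maximal operators related to oscillatory integrals in $\bbr^3$}, Duke Math. J. \textbf{96} (1999), 547--574.

\bibitem{na} S. Nakamura, \emph{The orthonormal Strichartz inequality on torus}, arXiv:1801.08309.

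\bibitem{ogt} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of solutions for the nonlinear Schr\"odinger equation with quartic potential and periodic boundary condition}, Lecture Notes in Math. \textbf{1450}, Springer, 1990, 236--251.

\bibitem{ozt} T. Ozawa and Y. Tsutsumi, \emph{Space-time estimates for null gauge forms and nonlinear Schr\"odinger equations}, Differential Integral Equations \textbf{11} (1998), 201--222.

\end{thebibliography}
\end{document}
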